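\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Kmax}{K_{\max}}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ov}{ov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{A Reduction For The Hard Side Of The Block Model Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

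\begin{abstract}
Consider a sparse stochastic block model with average degree $d$ and second eigenvalue $\lambda$. Decelle, Krzakala, Moore and Zdeborov\'a predicted that its communities can be detected efficiently exactly when $d\lambda^2>1$. Mossel, Neeman and Sly, Massouli\'e and later authors supplied the algorithms. We give a reduction for the other half of the prediction, which is sharp in the constant and covers every number of communities and every connectivity matrix with constant expected degree.

We show that whenever $d\lambda^2\le1$, the block model can be produced, up to $\eps n$ edges, from the output of a \emph{resilient local generator}. The same procedure turns truly random outputs into exactly $G(n,d/n)$. Resilience extends the $2$-resilience of Goldreich's generator to inputs that overlap. It involves no threshold, and it makes the outputs $\Omega(n)$-wise independent away from short cycles. Under the hypothesis that noisy resilient generators are pseudorandom, robust detection is therefore possible in polynomial time if and only if $d\lambda^2>1$.

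This hypothesis is broader than the classical one for pairwise independent constraints. From the classical one we deduce that no efficient algorithm certifies that the independent sets of $G(n,d/n)$ are smaller than $cn/\sqrt d$, which is optimal up to the constant.
\end{abstract}

\section{Introduction}

\subsection{The stochastic block model}

\begin{definition}[The stochastic block model]
Fix $q\ge2$, a positive probability vector $\pi$ on $[q]$, a number $d\ge1$, and a symmetric non-negative matrix $K$ with $\sum_jK(i,j)\pi_j=1$ for every $i$. In the model $\calG(n,d,\pi,K)$, the vertices $v\in[n]$ receive independent labels $\sigma_v\sim\pi$. Given the labels, each pair $\{u,v\}$ is independently an edge with probability $dK(\sigma_u,\sigma_v)/n$.
\end{definition}

The normalization gives every class the same expected degree; otherwise the degrees alone would reveal the structure. Diagonalizing $K$ in $L^2(\pi)$, we write
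\[
K(i,j)=1+\langle\phi(i),\Lambda\phi(j)\rangle,\qquad \lambda=\|\Lambda\|\le1,
\]
where $\phi:[q]\to\R^{q-1}$ has mean zero and identity covariance under $\pi$, and $\Lambda$ is diagonal. The model is \emph{symmetric} if $\pi$ is uniform and $K(i,j)=1\pm\lambda(q1_{\{i=j\}}-1)$ with $\lambda>0$. This case includes planted partitions and planted colorings.

\subsection{The block model below the threshold}

The following prediction comes from the cavity method~\cite{DKMZ}.

\begin{conjecture}\label{conj}
In polynomial time, $\calG(n,d,\pi,K)$ can be distinguished from $G(n,d/n)$, and its labels can be partially recovered, if $d\lambda^2>1$. Neither is possible if $d\lambda^2<1$.
\end{conjecture}

The value $d\lambda^2=1$ is the Kesten--Stigum threshold. For two symmetric communities, the first statement is the theorem of Mossel, Neeman and Sly~\cite{MNS} and of Massouli\'e~\cite{Mas}. More general models were treated in~\cite{BLM,AS}. The second statement holds for lack of information when there are two symmetric communities~\cite{MNS15}, and also three (see~\cite{MSS} for large degrees and the recent preprint~\cite{OAI} for all degrees). With five or more communities, exhaustive search can succeed below the threshold~\cite{AS,BMNN}. For planted colorings with $q$ large, it succeeds once $d$ is about $2q\log q$, while the threshold is $d=(q-1)^2$.

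In this range the conjecture is about computation, and a proof of it must rest on some assumption. The published evidence concerns restricted algorithms: polynomials of low degree~\cite{HS,BBKMW}, and semidefinite programs of degree two in the labels~\cite{BMR}. Combined with versions of the low-degree conjecture, the former gives conditional hardness~\cite{DHSS,Li}. Reductions from planted clique~\cite{BBH} concern much denser graphs and are not sharp in the constant. We know of no published reduction that locates the threshold in the sparse model.

Efficient algorithms above the threshold can be made to tolerate a linear number of wrong edges~\cite{BMR,DdNS,MRW,HHMRS}. We study the conjecture in this robust form.

\begin{definition}
An \emph{$\eps$-corruption} of the block model is a random graph, coupled with a sample from the model, that a.a.s.\ differs from it in at most $\eps n$ edges. \emph{Robust detection} is solvable if, for some $\eps>0$, an efficient algorithm a.a.s.\ rejects $G(n,d/n)$ and a.a.s.\ accepts every $\eps$-corruption.

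For a labelling $\tau:[n]\to[q]$, let $O_{ij}$ be the fraction of vertices with $(\sigma_v,\tau_v)=(i,j)$, and put $\ov(\sigma,\tau)=\sum_{i,j}(O_{ij}-\frac1q\sum_{i'}O_{i'j})^2$. In a symmetric model, \emph{robust recovery} is solvable if, for some $\eps,\delta>0$, an efficient algorithm given any $\eps$-corruption a.a.s.\ outputs $\tau$ with $\ov(\sigma,\tau)\ge\delta$.
\end{definition}

\subsection{Notation}

``Efficient'' means randomized and polynomial-time, and ``a.a.s.''\ means with probability tending to one. All parameters other than $n$ are constants. We put $\Kmax=\max K$, and $\|\cdot\|$ is the $\ell^2$ operator norm.

Let $\Gamma$ be the free group on $a_1,\dots,a_h$, with identity $o$. Its Cayley graph $\T$ is the $2h$-regular tree in which the edges $\{v,va_j\}$, $j\le h$, \emph{issue from} $v$. Left translations are automorphisms of $\T$. Subtrees are connected, and $B_r$ is the ball of radius $r$ around $o$.

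The \emph{host} $H$ is the graph on $[n]$ given by $h$ independent uniformly random permutations, written $v\mapsto va_j$. Then $vw$ is defined for all $v\in[n]$ and $w\in\Gamma$. For fixed $g$, the expected number of cycles in $H$ shorter than $g$ is bounded.

\section{Our results}

\begin{definition}
A \emph{local generator} is a function $F:\Omega^{B_r}\to\Sigma$, where $\Omega$ is a finite probability space and $\Sigma$ is a finite set. Given i.i.d.\ seeds $\omega_v\in\Omega$ on the vertices of $\T$ or of $H$, its outputs are
\[
y_v=F\big((\omega_{vw})_{w\in B_r}\big).
\]
It is \emph{resilient} if there is a $k$ such that the following holds on $\T$. For any two subtrees $A,B$ at distance more than $k$ from $o$, the output $y_o$ is independent of
\[
\big((y_v)_{v\ne o},\ \omega_A,\ \omega_B\big).
\]
\end{definition}

On $\T$, the outputs of a resilient generator are i.i.d., say with law $\mu$. A \emph{null instance} consists of $H$ and $n$ independent samples from $\mu$. A \emph{planted instance with noise $\eta$} consists of $H$ and the outputs on $H$, each independently replaced by a fresh sample from $\mu$ with probability $\eta$.

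\begin{hypothesis}\label{hyp}
For every resilient generator and every $\eta>0$, no efficient algorithm a.a.s.\ distinguishes null instances from planted instances with noise $\eta$.
\end{hypothesis}

The basic example is Goldreich's generator~\cite{Gol}, $y_v=P(\omega_{va_1},\dots,\omega_{va_h})$, where the value of $P$ is independent of any two of its arguments. It is resilient because its factor graph on $\T$ is a forest, and $A\cup B$ meets at most two of the branches at $o$. The noise serves to defeat Gaussian elimination.

Our main result is the following reduction, which is unconditional.

\begin{theorem}\label{thm:main}
Suppose that $d\lambda^2\le1$, and let $\eps>0$. There are a resilient generator, a noise rate $\eta>0$, and an efficient map $\Phi$ from instances to graphs such that
\begin{enumerate}[(i)]
\item the image of a null instance has the law $G(n,d/n)$, and
\item the image of a planted instance is an $\eps$-corruption of $\calG(n,d,\pi,K)$.
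\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:threshold}
Assume Hypothesis~\ref{hyp}. In every block model $\calG(n,d,\pi,K)$, robust detection is solvable if and only if $d\lambda^2>1$. In every symmetric model, the same is true of robust recovery.
\end{theorem}

The hypothesis asks for hardness only in situations where there is no signal at all of small order, as the next statement shows.

\begin{proposition}\label{prop:indep}
For every resilient generator there are $g,c>0$ such that $H$ a.a.s.\ has the following property. If $|S|\le cn$ and no vertex of $S$ is within distance $g$ of a cycle shorter than $g$, then $(y_v)_{v\in S}$ are i.i.d.\ with law $\mu$.
\end{proposition}

Theorem~\ref{thm:threshold} has two limitations. It does not exclude an algorithm that relies on the graph being entirely uncorrupted. Also, our generators read overlapping sets of seeds, and we do not know how to deduce Hypothesis~\ref{hyp} from its classical counterpart, which is the following.

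\begin{hypothesis}\label{hyp:classical}
Let $\nu$ be a pairwise uniform distribution on $[q]^D$, let $C,\eta>0$, and give $[n]$ i.i.d.\ uniform hidden labels in $[q]$. A planted $D$-tuple is obtained by drawing a vector from $\nu$ and then independent uniform vertices with those labels; with probability $\eta$ it is replaced by a uniform tuple. No efficient algorithm a.a.s.\ distinguishes $Cn$ independent planted tuples from $Cn$ uniform ones.
\end{hypothesis}

This is the usual planted constraint satisfaction hypothesis~\cite{FPV}, stated over a general finite alphabet; see~\cite{Fei,BKS} for refutation versions and~\cite{KMOW} for evidence. It already yields hardness at the Kesten--Stigum scale, though not with the sharp constant.

\begin{theorem}\label{thm:indset}
Assume Hypothesis~\ref{hyp:classical}, and let $q\ge\sqrt d$ be an odd prime. No efficient algorithm outputs a valid upper bound on the independence number of every graph, and a.a.s.\ outputs less than $n/(5q)$ on $G(n,d/n)$.
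\end{theorem}

For large $d$, the true independence number is about $2n\log d/d$, and the Lov\'asz function certifies $O(n/\sqrt d)$~\cite{CO}. Theorem~\ref{thm:indset} says that this order cannot be improved. Kothari, Potechin and Xu~\cite{KPX} proved a bound of this order for sum-of-squares proofs of constant degree, with a constant that deteriorates with the degree.

\subsection{Proof strategy}

Take $h$ large and $p=d/(2h)$. Give each edge $e=\{u,v\}$ of the host a coin $U_e$, uniform on $[0,1]$, and set
\begin{equation}\label{eq:ideal}
b^*_e=1\{U_e\le pK(\sigma_u,\sigma_v)\}.
\end{equation}
The edges with $b^*_e=1$ nearly form a block model. These bits come from a local generator, but it is not resilient: a bit can be correlated with a pair of labels on either side of it, however distant. The correlation decays exponentially, and its square is summable below the threshold. Our main technical result is that it can then be cancelled \emph{exactly} by changing few bits.

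\begin{theorem}\label{thm:generator}
Suppose that $\min K>0$, $p=d/(2h)$, $p\Kmax\le\frac14$ and $d\lambda^2<1-p$. For every $\eps>0$ there is a resilient generator with the following properties on $\T$.
\begin{enumerate}[(i)]
\item The seed at $v$ contains $\sigma_v\sim\pi$ and the coins of the edges issuing from $v$. These are independent, and each coin is only compared with finitely many numbers.
\item The output at $v$ lists a pair $(t_e,b_e)$ for each edge $e$ issuing from $v$. The $t_e$ are uniform on a finite set, the $b_e$ are Bernoulli$(p)$, and all are independent.
\item $\P[b_e\ne b_e^*]\le\eps$ for every edge $e$.
\end{enumerate}
\end{theorem}

We produce the bits in finitely many stages, each of which treats a sparse set of edges. Within a stage, we replace $\phi(\sigma_u)$ at each endpoint $u$ by a uniformly close local function $\psi_u$. These functions are chosen to be exactly pairwise uncorrelated, given the earlier outputs. No correlation can then travel along a path through two edges of the same stage, so the range of dependence stays finite.

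The construction of the $\psi_u$ needs the covariance operator of the $\phi(\sigma_u)$ to be close to the identity. This is where $d\lambda^2<1$ is used. Independent noise cancels most of the covariance. It cannot do so exactly and locally, because the row sums of the covariance may be large even when its norm on the tree is small. We deal with this by a polynomial filter whose effect on the tree is exponentially small in its degree.

Section~\ref{sec:reduction} deduces Theorems~\ref{thm:main} and~\ref{thm:threshold} from Theorem~\ref{thm:generator}. Sections~\ref{sec:paths}--\ref{sec:generator} prove Theorem~\ref{thm:generator}, and Section~\ref{sec:rest} proves the two remaining statements.

\subsection{Connections with pseudorandomness}

The view of a planted problem as a local pseudorandom generator goes back to Goldreich~\cite{Gol}. Pairwise independence is the standard sufficient condition for a constraint satisfaction problem to resist semidefinite programming~\cite{BCK,KMOW}. Block models lie outside this theory, since they are defined by pair correlations. Theorem~\ref{thm:generator} says that below the threshold these correlations are removable.

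The low-degree conjecture~\cite{Hop} predicts hardness whenever the advantage of low-degree polynomials is bounded; see~\cite{HKKLMT} for what is known to follow from such a bound. By Proposition~\ref{prop:indep}, Hypothesis~\ref{hyp} concerns only the extreme case in which, away from short cycles, the advantage is exactly zero up to linear degree. Bounded independence alone does not imply pseudorandomness~\cite{HW}, but the counterexamples there come from algebraic codes, not from local rules on random graphs. In dense models, Bandeira, Kunisky and Wein~\cite{BKW} also obtain a sharp spectral constant by a reduction, starting from a vector planted in a random subspace. Their argument relies on rotation invariance.

\section{The reduction and its correctness}\label{sec:reduction}

In this section we assume Theorem~\ref{thm:generator}. Replacing $K$ by $(1-t)K+t$ multiplies $\lambda$ by $1-t$, preserves symmetry, and changes $O(tn)$ edges under the obvious coupling. We may therefore suppose that $\min K>0$ and $d\lambda^2<1$. The hypotheses of Theorem~\ref{thm:generator} then hold for all large $h$.

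\subsection{The reduction}

The map $\Phi$ keeps the host edges with $b_e=1$, and then corrects for the difference between random permutations and independent edges.

\begin{lemma}\label{lem:rewire}
Let $d'=2hp'$. Suppose that $(p'+o(1))n$ edges of each permutation are marked. There is an efficient procedure that a.a.s.\ changes the graph of marked edges in at most $d'^2n/h$ edges. If the marks are i.i.d.\ Bernoulli$(p')$ and independent of $H$, then its output has the law $G(n,d'/n)$.
\end{lemma}

\begin{proof}
List the marked pairs $(v,va_j)$ of each permutation in random order. Process the sequence of first coordinates from left to right. If $z$ distinct vertices have been written so far, then with probability $z/n$ write a uniformly chosen one of them, and otherwise copy the current entry. Treat the second coordinates in the same way. Pool and shuffle all the pairs. Then delete pairs or add uniform ones, so that their number becomes an independent Poisson variable with mean $-\frac{n^2}2\log(1-\frac{d'}n)$. Finally, discard loops and repetitions.

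An $i$th entry is altered with conditional probability at most $i/n$. So a.a.s.\ at most $(hp'^2+o(1))n$ pairs are altered, and the later steps change $o(n)$ edges.

For independent marks, the two sequences of coordinates are independent uniform sequences of distinct vertices. By symmetry, a copied entry is uniform among the vertices not yet written. Hence the written pairs are i.i.d.\ uniform, and Poisson splitting gives $G(n,d'/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the generator of Theorem~\ref{thm:generator} with error $\eps'$. Let $\Phi$ apply Lemma~\ref{lem:rewire} to the edges with $b_e=1$. This gives (i).

Consider a planted instance. The host converges locally to $\T$, so by Chebyshev's inequality the frequency of any local event converges in probability to its probability on $\T$. Thus each permutation has $(p+o(1))n$ marked edges. Moreover, a.a.s.
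\begin{equation}\label{eq:few}
\text{the observed bits differ from the $b_e^*$ on at most $2h(\eps'+\eta)n$ edges.}
\end{equation}
By Lemma~\ref{lem:rewire}, the edges with $U_e\le p\Kmax$ are within $(d\Kmax)^2n/h$ edges of a copy of $G(n,d\Kmax/n)$ that is independent of $\sigma$. Keep each edge $\{u,v\}$ of both graphs with probability $K(\sigma_u,\sigma_v)/\Kmax$, using the same coin for common edges. The first graph becomes $\{e:b_e^*=1\}$, and the second becomes a block model with labels $\sigma$.

So the output of $\Phi$ is a.a.s.\ within $\big(2(d\Kmax)^2/h+2h(\eps'+\eta)+o(1)\big)n$ edges of the block model. Choose $h$ large, and then $\eps'$ and $\eta$ small.
\end{proof}

\subsection{Detection and recovery}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
When $d\lambda^2>1$, robust detection is solvable by a theorem of Banks, Mohanty and Raghavendra~\cite{BMR}, and robust recovery by a theorem of Mohanty, Raghavendra and Wu~\cite{MRW}. When $d\lambda^2\le1$, a robust test composed with $\Phi$ would contradict Hypothesis~\ref{hyp}.

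Suppose that robust recovery is solvable in a symmetric model with $d\lambda^2<1$, with parameters $\eps,\delta$. Put $p=d/(2h-2)$, and apply Theorem~\ref{thm:generator} with degree $2hp$ and error $\eps'$; this is allowed for large $h$. Run the algorithm on the edges with $b_e=1$ in the first $h-1$ permutations, and call its output $\tau$. As in the last proof, in the planted case its input is an $\eps$-corruption, provided that $h$ is large and then $\eps',\eta$ are small. Use the last permutation to compute
\[
Z(\tau)=\sum_v\big(b_{\{v,va_h\}}-p\big)1_{\{\tau_v=\tau_{va_h}\}}.
\]
In the null case, $Z(\tau)$ has mean zero and variance at most $n$.

In the planted case, let $Z^*$ be the same sum with $b^*$ in place of $b$. By~\eqref{eq:few}, $|Z-Z^*|\le2h(\eps'+\eta)n$. Condition on $\sigma$, on the first $h-1$ permutations and their coins, and on the randomness of the algorithm. For a fixed labelling $\tau$,
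\[
\E Z^*(\tau)=\pm np\lambda\Big(q\sum_{i,j}O_{ij}^2-\sum_j\big(\sum_iO_{ij}\big)^2\Big)=\pm np\lambda q\,\ov(\sigma,\tau).
\]
By Azuma's inequality, $Z^*(\tau)$ deviates from its mean by $np\lambda\delta/2$ with probability at most $2e^{-cn}$, where $c>0$ does not depend on $\eps'$ or $\eta$.

By~\eqref{eq:few}, the input to the algorithm a.a.s.\ lies in a list of graphs that is determined by the conditioning. This list has size at most $e^{cn/2}$ when $\eps'+\eta$ is small. A union bound over the list shows that a.a.s.\ $|Z(\tau)|\ge np\lambda\delta$, after decreasing $\eps'+\eta$ if necessary. This contradicts Hypothesis~\ref{hyp}.
\end{proof}

\section{Weighted path bounds}\label{sec:paths}

From now until the end of Section~\ref{sec:generator}, we work on $\T$ under the hypotheses of Theorem~\ref{thm:generator}. For an edge with bit $b_e$, put
\[
\Lambda_e=\begin{cases}\Lambda&\text{if }b_e=1,\\ -\frac p{1-p}\Lambda&\text{if }b_e=0,\end{cases}
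\qquad w_e=\|\Lambda_e\|^2 .
\]
For a subforest $T\subset\T$, let $W_\ell(v;T)$ be the sum of $\prod_{e\in\gamma}w_e$ over the paths $\gamma\subset T$ of length $\ell$ that start at $v$. If the bits are i.i.d.\ Bernoulli$(p)$, then
\[
w_e\le\lambda^2\le\beta_0,\qquad\text{where }\beta_0:=2h\,\E w_e=\frac{d\lambda^2}{1-p}<1 .
\]
Fix $\beta\in(\beta_0,1)$.

\begin{lemma}\label{lem:growth}
If the bits are i.i.d.\ Bernoulli$(p)$, then $(2h)^L\,\P[W_L(o;\T)>\beta^L]\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Expand $W_L^s$ as a sum over $s$ paths, and add the paths one at a time. A new path follows an earlier one for some number $j\ge0$ of steps, and then uses only new edges. Bound the repeated weights by $\lambda^2$; the new weights are independent of the earlier ones. The new path thus contributes a factor of at most $s\sum_{j\le L}\lambda^{2j}\beta_0^{L-j}\le s(L+1)\beta_0^L$. Hence $\E W_L^s\le(s(L+1))^s\beta_0^{sL}$. Apply Markov's inequality with $s$ so large that $2h(\beta_0/\beta)^s<1$.
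\end{proof}

The next lemma is a weighted form of Haagerup's inequality~\cite{Haa}.

\begin{lemma}\label{lem:norm}
Suppose that $W_j(v;T)\le C_0\beta^j$ for all $v$ and $j$. Let $D$ be a block matrix indexed by the vertices. Suppose that $\|D(u,v)\|^2\le\prod_{e\in\gamma}w_e$ when $u,v$ are joined by a path $\gamma\subset T$ of length $\ell$, and that $D(u,v)=0$ otherwise. Then $\|D\|\le(\ell+1)C_0\beta^{\ell/2}$.
\end{lemma}

\begin{proof}
Root each component of $T$. Call the vertex of $\gamma$ nearest to the root its apex. Split $D$ into $\ell+1$ parts according to the distance $j$ from $u$ to the apex. Within one part, different apexes use disjoint rows and disjoint columns. The submatrix with apex $x$ has norm at most $(W_j(x;T)W_{\ell-j}(x;T))^{1/2}\le C_0\beta^{\ell/2}$, by Cauchy--Schwarz.
\end{proof}

\section{Removing pair correlations}\label{sec:decorrelation}

\begin{definition}
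Let $T$ be a spanning subforest of $\T$. A family $X=(X_v)$ of random variables is a \emph{field of range $k$ on $T$} if $X_A$ and $X_B$ are independent whenever $A,B$ are disjoint subtrees of $\T$ whose connecting path has length at least $k$ or contains an edge outside $T$.
\end{definition}

In particular, the components of $T$ are mutually independent. In this section, $X$ is such a field, and each $X_v$ contains a label $\sigma_v$ with law $\pi$. We write $\phi_v=\phi(\sigma_v)$. An \emph{index} $a$ is a vertex together with one of the $q-1$ coordinates, and $\phi_a$ is the corresponding scalar. Constants may depend on $\pi$, $h$ and $k$, but not on $T$ or $X$.

\begin{lemma}\label{lem:moments}
For every integer $t\ge1$ there is an $A_t$ such that $\E(\sum_ac_a\phi_a)^{2t}\le A_t\|c\|_2^{2t}$ for all finitely supported $c$.
\end{lemma}

\begin{proof}
Take $2t$ indices, and consider the subtree that they span. Suppose that it contains a path of length $k$ with no branch point and none of the indices in its interior. Then the two sides of the path are independent. Repeating this, we split the indices into independent groups of diameter at most $4tk$. The product of the $\phi_a$ has mean zero if some group is a singleton. For a group of size $s\ge2$, the sum of $\prod|c_a|$ over all placements of diameter at most $4tk$ is $O(\sum_a|c_a|^s)=O(\|c\|_2^s)$, by the AM--GM inequality. Sum over the ways to form the groups.
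\end{proof}

\begin{lemma}\label{lem:decorrelate}
For $0<\delta<1$ and $\theta>0$ there is a $\rho$ with the following property. Let $S$ be a set of vertices, let $C$ be the covariance matrix of $(\phi_u)_{u\in S}$, and suppose that $\|C-I\|\le\delta$. Attach i.i.d.\ noise to the vertices. Then there are random vectors $\psi_u$, $u\in S$, each a function of the labels and noise within distance $\rho$ of $u$ in $T$, such that
\begin{enumerate}[(i)]
\item $\E\psi_u=0$, and $\E\psi_u\psi_{u'}^{\mathsf T}=0$ for $u\ne u'$;
\item every coordinate of $\psi_u-\phi_u$ is bounded by $18\sqrt\delta$;
\item the matrix $\big(\E(\psi_u-\phi_u)\phi_v^{\mathsf T}\big)_{u\in S,v\in\Gamma}$ has norm at most $\theta$.
\end{enumerate}
The rule defining $\psi_u$ commutes with translations, and it depends only on $T$, $S$ and the law of $X$ within distance $\rho$ of $u$. The noise consists of finitely many finite-valued variables, together with finitely many uniform variables that are only compared with thresholds.
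\end{lemma}

\begin{proof}
Put $\gamma=\sqrt{5\delta}$. We will take $\psi=\phi+\bar Z+\zeta+\zeta'$, where the three corrections are bounded by $2\gamma$, $2\gamma$ and $4\gamma$. This gives (ii). All the matrices below vanish between different components of $T$, so the construction takes place within components.

\medskip\noindent\emph{Step 1: a filter.}
Let $M\ge4$ bound the absolute row sums of the covariance matrix of all the $\phi_v$. For a large integer $J$, consider the polynomial
\[
f(x)=\P\big[\Bin(J,x/M)\le(1+2\delta)J/M\big],
\]
which has degree at most $J$. With $c=2\delta^2/M^2$, Hoeffding's inequality gives $0\le1-f\le e^{-cJ}$ on $[0,1+\delta]$ and $0\le f\le e^{-cJ}$ on $[1+3\delta,M]$. Also $0\le f\le1$ on $[0,M]$. Hence, for large $J$,
\[
s(x):=1+3\delta-xf(x)^2
\]
is non-negative on $(-\infty,M]$, and is at most $5\delta$ on $[1-\delta,1+\delta]$. Set $Z=(f(C)-I)\phi$ and $N=s(C)$. Then
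\begin{equation}\label{eq:filter}
\operatorname{Cov}(\phi+Z)=(1+3\delta)I-N,\qquad \|N\|\le\gamma^2,\qquad\|f(C)-I\|\le e^{-cJ}.
\end{equation}

We claim that $N=VV^{\mathsf T}$ for a local matrix $V$. A polynomial that is non-negative on $(-\infty,M]$ can be written as $s_0+(M-x)s_1$, where $s_0$ and $s_1$ are sums of two squares and have no larger degree~\cite[Part VI, Problem 45]{PS}. Moreover,
\[
MI-C=\sum_{a\ne b}\frac{|C_{ab}|}2(e_a-\sgn(C_{ab})e_b)(e_a-\sgn(C_{ab})e_b)^{\mathsf T}+\sum_a\Big(M-\sum_b|C_{ab}|\Big)e_ae_a^{\mathsf T},
\]
where the first sum is over ordered pairs. Together these give $V$. Its columns are attached to vertices, boundedly many to each, and a column is supported within distance $O(J)$ of its vertex.

\medskip\noindent\emph{Step 2: truncation.}
Let $\bar Z_a$ be $Z_a1_{\{|Z_a|\le\gamma\}}$ minus its mean. By Lemma~\ref{lem:moments} and~\eqref{eq:filter},
\[
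\E(Z_a-\bar Z_a)^2\le\gamma^{2-2t}\,\E Z_a^{2t}\le A_t\gamma^{2-2t}e^{-2tcJ}.
\]
Replacing $Z$ by $\bar Z$ therefore changes each entry of $\operatorname{Cov}(\phi+Z)$, and each $\E Z_a\phi_b$, by $O_{t,\delta}(e^{-tcJ})$. These entries vanish beyond distance $O(J)$, so each row or column has at most $e^{c'J}$ non-zero entries, where $c'$ does not depend on $t$. Fix $t>c'/c$. Then the absolute row and column sums of the changes tend to zero as $J\to\infty$.

The matrix $(\E Z_a\phi_b)$ has norm at most $Me^{-cJ}$. The corrections $\zeta,\zeta'$ will be centered and independent of $X$. So (iii) follows from Schur's test when $J$ is large.

\medskip\noindent\emph{Step 3: bounded noise.}
Let $g$ be the image under $V$ of a vector of i.i.d.\ standard normals, so that $g$ has covariance $N$. As in proofs of Grothendieck's inequality~\cite{Kri}, we use the sine to make it bounded:
\[
\zeta_a=\gamma\,e^{N_{aa}/(2\gamma^2)}\sin(g_a/\gamma).
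\]
Then $|\zeta_a|\le2\gamma$ and $\E\zeta_a\zeta_b=\gamma^2\sinh(N_{ab}/\gamma^2)$. Since $|\sinh x-x|\le|x|^3$ for $|x|\le1$,
\[
\sum_b|\E\zeta_a\zeta_b-N_{ab}|\le\gamma^{-4}\sum_b|N_{ab}|^3\le\gamma^{-4}\|N\|^3\le\gamma^2 .
\]
Let $Y$ be the off-diagonal part of the covariance of $\phi+\bar Z+\zeta$. By~\eqref{eq:filter} and Step 2, its absolute row sums are at most $\frac32\gamma^2$ for large $J$. Fix such a $J$.

Now round the normals, symmetrically, to finitely many values. Each $\zeta_a$ is a Lipschitz function of boundedly many of them. So a fine enough rounding keeps the row sums of $Y$ below $2\gamma^2$, and it keeps $\E\zeta_a=0$.

\medskip\noindent\emph{Step 4: exact cancellation.}
Propose each unordered pair $\{a,b\}$ independently with probability $|Y_{ab}|/(8\gamma^2)$. A proposed pair meets no other proposed pair with probability at least $\frac12$. Keep only such isolated pairs, and thin them independently so that $\{a,b\}$ is kept with probability exactly $|Y_{ab}|/(16\gamma^2)$. For each kept pair take an independent uniform sign $\xi$, and set
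\[
\zeta'_a=4\gamma\xi,\qquad\zeta'_b=-4\gamma\sgn(Y_{ab})\xi .
\]
Set $\zeta'=0$ elsewhere. Then $\E\zeta'_a\zeta'_b=-Y_{ab}$ for $a\ne b$, which proves (i).

Every step is local and commutes with translations. The variables belonging to an unordered pair can be stored at one of its ends by a translation-invariant rule, because $\Gamma$ has no element of order two.
\end{proof}

\section{The generator}\label{sec:generator}

\subsection{The construction}

The parameters are chosen in the order $L,\delta,R,m,\theta$.
\begin{itemize}
\item By Lemma~\ref{lem:growth}, take $L$ with $\frac2p(2h)^L\,\P[W_L(o;\T)>\beta^L]\le\eps/3$. Put $C_0=(2h/\beta)^L$ and $M_*=\sum_{\ell\ge0}(\ell+1)C_0\beta^{\ell/2}$.
\item Take $\delta$ so small that Lemma~\ref{lem:decorrelate}(ii) implies
\begin{equation}\label{eq:close}
|\langle\psi_u,\Lambda\psi_v\rangle-\langle\phi_u,\Lambda\phi_v\rangle|\le\min(\min K,\eps/3).
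\end{equation}
\item Take $R>2L+1$ with $\sum_{\ell\ge R}(\ell+1)C_0\beta^{\ell/2}\le\delta/2$.
\item Take $m$ so large that an edge has at most $\eps m/3$ other edges within distance $R$. Put $\theta=\frac\delta2(2M_*+2)^{-m}$.
\end{itemize}

The seeds give every edge an independent uniform \emph{stage} $t_e\in[m]$. They also give every vertex $m$ independent batches of noise. Let $X^i_v$ consist of $\sigma_v$ and the first $i$ batches at $v$. Let $\calF_i$ be generated by all the stages and by the bits of the edges with $t_e\le i$. We call the stages and bits \emph{marks}.

Let $T_0$ be the forest with no edges. For $i=1,\dots,m$, we proceed as follows.
\begin{itemize}
\item Call an edge $e$ of stage $i$ \emph{active} if it passes two tests. First, no other edge of stage $i$ is within distance $R$. Second, with $w_e$ set to $\lambda^2$, we have $W_L(v;T_{i-1}\cup\{e\})\le\beta^L$ for all $v$ within distance $L$ of $e$. Add the active edges to $T_{i-1}$ to form $T_i$, and let $S_i$ be the set of their endpoints.
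\item Apply Lemma~\ref{lem:decorrelate} to $S_i$ and to the conditional law of $X^{i-1}$ given $\calF_{i-1}$, using the $i$th batch of noise. This gives $\psi_u$ for $u\in S_i$.
\item For an active edge $e=\{u,v\}$, set $b_e=1\{U_e\le p(1+\langle\psi_u,\Lambda\psi_v\rangle)\}$. For any other edge of stage $i$, set $b_e=1\{U_e\le p\}$.
\end{itemize}
The thresholds in the last step lie in $[0,1]$ by~\eqref{eq:close}. We show below that the lemma does apply.

At most one active edge of a given stage is within distance $L$ of any vertex. Hence $W_L(v;T_i)\le\beta^L$ for all $v$ and $i$. Cutting a path into pieces of length $L$ gives $W_j(v;T_i)\le C_0\beta^j$ for all $j$.

Let $\Lambda^{(i)}$ be the block matrix with $\Lambda_e$ in positions $(u,v)$ and $(v,u)$ for each active edge $e=\{u,v\}$ of stage $i$. Its norm is at most one. Define
\[
D_0=I,\qquad D_i=D_{i-1}+D_{i-1}\Lambda^{(i)}D_{i-1}.
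\]
By induction, the diagonal blocks of $D_i$ are the identity. Every other block is either zero or the product of the $\Lambda_e$ along a path in $T_i$. Distinct vertices of $S_i$ in the same component of $T_{i-1}$ are at distance at least $R$. So Lemma~\ref{lem:norm} gives
\begin{equation}\label{eq:D}
\|D_i\|\le M_*,\qquad\big\|D_{i-1}|_{S_i\times S_i}-I\big\|\le\delta/2 .
\end{equation}

\subsection{The conditional law of the seeds}

\begin{lemma}\label{lem:induction}
For $0\le i\le m$ the construction is well defined through stage $i$, and there is a constant $k_i$ such that the following statements hold.
\begin{enumerate}[(a)]
\item Given the stages, the bits with $t_e\le i$ are i.i.d.\ Bernoulli$(p)$.
\item Given $\calF_i$, the family $X^i$ is a field of range $k_i$ on $T_i$, and each $\sigma_v$ has law $\pi$. For a finite subtree $A$, the conditional law of $X^i_A$ depends only on the marks within distance $k_i$ of $A$.
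\item The covariance matrix $C_i$ of $(\phi_v)$ given $\calF_i$ satisfies $\|C_i-D_i\|+\theta\le(2M_*+2)^i\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $i=0$ is immediate. Assume the lemma for $i-1$. By (c) and~\eqref{eq:D}, the hypothesis of Lemma~\ref{lem:decorrelate} holds for $S_i$. Let $\rho$ be the resulting radius, and let $\nu$ be the law of $X^i$ given $\calF_{i-1}$. This is a field of range $k_{i-1}$ on $T_{i-1}$. We call the components of $T_{i-1}$ \emph{old components}, and the active edges of stage $i$ \emph{new edges}.

\medskip\noindent\emph{The conditional law.}
Let $E$ be a finite set of edges of stage $i$. Relative to the product of $\nu$ and independent Bernoulli$(p)$ laws, the joint law of $X^i$ and $(b_e)_{e\in E}$ has density
\begin{equation}\label{eq:density}
\prod_{\text{new }e=\{u,v\}\in E}\big(1+\langle\psi_u,\Lambda_e\psi_v\rangle\big).
\end{equation}
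Fix a finite subtree $A$. Among the new edges of $E$ outside $A$, choose one that has no other beyond it, as seen from $A$. The old component of its far endpoint is disjoint from $A$ and enters no other factor. Since $\E\psi=0$, its factor integrates to one. In this way we remove all the factors outside $A$.

Taking $A$ to be a single vertex proves (a), and shows that $\sigma_v\sim\pi$. Letting $E$ increase, we also see that the law of $X^i_A$ given $\calF_i$ is obtained from $\nu$ by tilting with the factors~\eqref{eq:density} of the new edges in $A$. These factors involve only the $\rho$-neighborhood of $A$. By the inductive hypothesis and the locality in Lemma~\ref{lem:decorrelate}, this law depends only on marks within a bounded distance of $A$.

\medskip\noindent\emph{The range.}
Let $A,B$ be disjoint finite subtrees with connecting path $P$. Their joint law is given by the factors in $A\cup P\cup B$. We claim that $X^i_A$ and $X^i_B$ are independent in each of the following cases.
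\begin{enumerate}[1.]
\item \emph{$P$ has an edge outside $T_i$.} The two sides of this edge are independent under $\nu$, and every factor depends on only one side.
\item \emph{$P\subset T_i$ has at least two new edges.} Take two consecutive ones, and let $Q$ be the old component between them. It is disjoint from $A\cup B$, and it enters only these two factors, through $\psi_v$ and $\psi_{u'}$ for some $v\ne u'$. By Lemma~\ref{lem:decorrelate}(i), integrating over $Q$ replaces the product of the two factors by one. What remains splits as in the first case.
\item \emph{$P\subset T_i$ has at most one new edge, and its length exceeds $2(k_{i-1}+2\rho)$.} Then $P$ contains a path of length $k_{i-1}+2\rho$ in $T_{i-1}$. The variables and factors on its two sides depend on two subtrees at distance at least $k_{i-1}$, and these are independent under $\nu$.
\end{enumerate}
This proves (b).

\medskip\noindent\emph{The covariance.}
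Let $\Psi=(\E_\nu\psi_u\phi_v^{\mathsf T})_{u\in S_i,v\in\Gamma}$, extended by zero to the other rows. We claim that
\[
C_i=C_{i-1}+\Psi^{\mathsf T}\Lambda^{(i)}\Psi .
\]
Indeed, the covariance of two vertices $x,y$ in the same old component is unchanged. If their old components are joined by a new edge $e=\{u,v\}$, then~\eqref{eq:density} gives the covariance $\Psi(u,x)^{\mathsf T}\Lambda_e\Psi(v,y)$. In all other cases it is zero, by cases 1 and 2 above.

Put $z=\|C_{i-1}-D_{i-1}\|+\theta\le1$. By Lemma~\ref{lem:decorrelate}(iii), $\Psi$ is within $z$ in norm of the rows of $D_{i-1}$ indexed by $S_i$. With~\eqref{eq:D}, this gives $\|C_i-D_i\|+\theta\le z+z(2M_*+1)$, which is (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generator}}

Each bit is computed from the seeds within a bounded distance, by a rule that commutes with translations. A bounded ball has only finitely many configurations of marks. So the noise and the coins are compared with only finitely many thresholds, to which we add those in~\eqref{eq:ideal}. We have therefore defined a local generator satisfying (i). Statement (ii) is Lemma~\ref{lem:induction}(a).

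An edge $e$ fails the first test with probability at most $\eps/3$. Suppose that it fails the second. Then, with $b_e$ set to one, one of the at most $2(2h)^L$ vertices $v$ near $e$ has $W_L(v;\T)>\beta^L$. The bits are i.i.d., so this has probability at most $\eps/3$ by the choice of $L$. Finally, $e$ is active and has $b_e\ne b_e^*$ with probability at most $\eps/3$, by~\eqref{eq:close}. This proves (iii).

It remains to prove resilience. Given $\calF_m$ and $X^m$, the coins are independent. Each is uniform on an interval determined by $X^m$ and the marks within a bounded distance. So Lemma~\ref{lem:induction}(b) extends to the full seeds, with some constant $k\ge2$. That is, given all the outputs, the seeds on two subtrees at distance at least $k$ are independent, and the law of the seeds on a finite subtree depends only on marks within distance $k$ of it.

Let $A,B$ be finite subtrees at distance more than $3k$ from $o$. If they are at distance at least $k$ from each other, then the conditional law of $(\omega_A,\omega_B)$ is a product of two laws, neither of which depends on $y_o$. Otherwise $A\cup B$ lies in one subtree at distance more than $2k$ from $o$, and again the conditional law does not depend on $y_o$. The outputs are independent, so $y_o$ is independent of $((y_v)_{v\ne o},\omega_A,\omega_B)$. Infinite subtrees follow by exhaustion. \qed

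\section{Bounded independence and independent sets}\label{sec:rest}

\subsection{Proof of Proposition~\ref{prop:indep}}

Let $r$ be the radius of the generator and $k$ its resilience constant. Put $\ell=k+3r+1$ and $g=2\ell+1$, and fix $\delta<1/(6\ell)$. By the standard first moment bound, there is a $c'>0$ such that a.a.s.\ every subgraph of $H$ with $z\le c'n$ vertices has at most $(1+\delta)z$ edges. Take $c=c'/|B_r|$.

We use induction on $|S|$. Let $N$ be the union of the walks of length at most $r$ from $S$. It has at most $c'n$ vertices and no cycle shorter than $g$. If $N$ is a forest, then it embeds in $\T$ preserving the edge labels, and we are done.

Otherwise, the $2$-core of $N$ contains a path of length $2\ell$ whose interior vertices have degree two in the core. This is clear if the core has a component that is a cycle. If it does not, and it has $z$ vertices, then it is the union of at most $3\delta z$ maximal paths of this kind. Their total length is at least $z$, so one of them is long enough.

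Let $N'$ be this path together with the trees of $N$ that hang from its interior vertices. Let $A$ and $B$ be the parts of $N'$ within distance $2r$ of its two ends. Choose $v\in S$ within distance $r$ of the midpoint. Every output in $S$ is either a function of the seeds in $N'$, or a function of $\omega_A$, $\omega_B$ and the seeds outside $N'$. The output $y_v$ is of the first kind, and $v$ is at distance more than $k$ from $A\cup B$. Embed $N'$ in $\T$. Resilience shows that $y_v$ has law $\mu$ and is independent of the other outputs in $S$, which completes the induction. \qed

\subsection{Proof of Theorem~\ref{thm:indset}}

We define a distribution $\nu$ on vectors $(s_*,(s_t)_{t\in\F_q^2})$ with entries in $\F_q$. Choose $a\in\F_q^2$ and $b\in\F_q$ uniformly. Independently, let $Q(x,y)$ be $xy$ or $x^2-\kappa y^2$ with equal probability, where $\kappa$ is a fixed non-square. Set
\[
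s_*=b,\qquad s_t=b+Q(t+a).
\]
For $t\ne t'$, the difference $s_t-s_{t'}$ is a non-constant affine function of $a$, so $(s_t,s_{t'})$ is uniform. The first form takes the value zero $2q-1$ times, and every other value $q-1$ times. The second takes the value zero once, and every other value $q+1$ times. Hence $Q(t+a)$ is uniform, and so is $(s_*,s_t)$. Thus $\nu$ is pairwise uniform. For the second form, the only $t$ with $s_t=s_*$ is $t=-a$, which is uniformly distributed.

Take $C=3$ and $\eta=\frac1{10}$ in Hypothesis~\ref{hyp:classical}. Given the tuples, we build a graph. Each vertex $v$ draws an independent Poisson number $N_v$ with mean $-\frac n2\log(1-\frac dn)=\frac d2+o(1)$. It finds the first tuple with $v$ in position $*$, and it \emph{chooses} the first $N_v$ of the other entries. If there is no such tuple, or if $N_v>q^2$, then it chooses $N_v$ fresh uniform vertices instead. Join each vertex to those that it chooses, and discard loops and repetitions. If the tuples are uniform, then the result is exactly $G(n,d/n)$.

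In the planted case, let $I$ be the set of vertices that have label zero and choose no vertex with label zero. Every edge is chosen by one of its endpoints, so $I$ is an independent set. A vertex $v$ with label zero belongs to $I$ if its tuple exists, was not replaced by noise, uses the second form, and does not have $-a$ among its first $N_v$ positions. The last event has probability at least $1-\E N_v/q^2\ge\frac12-o(1)$. By the law of large numbers, a.a.s.
\[
|I|\ge\big(1-e^{-3}\big)\cdot\frac9{10}\cdot\frac n{4q}-o(n)>\frac n{5q}.
\]
An algorithm as in the theorem would therefore distinguish the two cases. \qed

\end{document}
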